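\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wce}{\operatorname{wce}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\seeproof}[1]{\noindent The proof is on page~\pageref{#1}.\medskip}

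\begin{document}

\title[Minimal energy points on the sphere]{Minimal energy points on the sphere:
optimal discrepancy, cubature, and nodal products}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $0\le s\le1$, where $s=0$ denotes the logarithmic case. We prove that
every $N$-point minimizer of the Riesz $s$-energy on the two-dimensional
sphere integrates functions in the Sobolev space $H^t$ with the optimal error
$N^{-t/2}$, for all $1<t\le5/2-s$. In particular, the solutions of the Thomson
problem have $L^2$ spherical-cap discrepancy of the optimal order $N^{-3/4}$.
Elliptic Fekete configurations are optimal cubature nodes up to $H^{5/2}$,
and the local geometric means of their nodal products converge to the global
one at a polynomial rate. The proof compares a minimizer with configurations
obtained by cutting the sphere along a circle and sliding one side along the
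cut, at all scales simultaneously.
\end{abstract}

\maketitle

\section{Introduction}

We ask how accurately the minimizers of the logarithmic and Riesz energies
reproduce the uniform measure on the sphere.

\subsection{Notation and energies}

We denote by $\sigma$ the uniform probability measure on $\Sphere^2\subset\R^3$,
by $|x-y|$ the chordal distance, by $\dist$ the geodesic distance, and by
$B(p,r)$ the closed cap of geodesic radius $r$. For
$\omega_N=\{x_1,\dots,x_N\}\subset\Sphere^2$, $N\ge2$, put
\[
E_s(\omega_N):=\sum_{i\ne j}k(|x_i-x_j|),\qquad
k(t):=\begin{cases}-\log t,&s=0,\\ t^{-s},&s>0.\end{cases}
\]
An \emph{$s$-minimizer} is a global minimizer of $E_s$ among $N$-point
configurations. For $s=0$ these are the \emph{elliptic Fekete configurations},
and for $s=1$ they are the solutions of the \emph{Thomson problem}; see
\cite{BHS}. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on
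$s$, and on the Sobolev exponent $t$ when it appears.

\subsection{Spherical-cap discrepancy}

Let $\mathcal D(q,r):=\#(\omega_N\cap B(q,r))-N\sigma(B(q,r))$ and
\[
D_\infty(\omega_N):=\frac1N\sup_{q,r}|\mathcal D(q,r)|,\qquad
D_2(\omega_N)^2:=\frac1{N^2}\int_0^\pi\!\!\int_{\Sphere^2}
\mathcal D(q,r)^2\dd\sigma(q)\sin r\dd r.
\]
Stolarsky's identity \cite{Stolarsky} reads
\begin{equation}\label{eq:stolarsky}
\frac43N^2-\sum_{i,j}|x_i-x_j|=4N^2D_2(\omega_N)^2,
\end{equation}
and Beck \cite{Beck} proved that $D_2(\omega_N)\gtrsim N^{-3/4}$ for every
configuration. This order is attained; an explicit example was found
recently in \cite{BMO}.

\begin{problem}\label{prob:discrepancy}
Do $s$-minimizers satisfy $D_2(\omega_N)\lesssim N^{-3/4}$?
\end{problem}

For elliptic Fekete configurations, Lev and Ortega-Cerd\`a \cite{LOC} proved
$D_\infty\lesssim N^{-1/2}$, from which Etayo \cite[Corollary~2.3]{Etayo}
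obtained the same bound for $D_2$. For the Thomson problem, G\"otz \cite{Gotz}
proved $D_\infty\lesssim N^{-1/2}\log N$. Marzo and Mas \cite{MM} give bounds
for all $0\le s<2$, with smaller exponents. We know of no better published
estimate for $D_2$.

\subsection{Cubature and strength}

Let $Y_{\ell j}$ be the spherical harmonics, orthonormal in $L^2(\sigma)$. For
$t>1$, the worst-case error of the rule $f\mapsto N^{-1}\sum_if(x_i)$ on the unit
ball of $H^t(\Sphere^2)$ is given by
\begin{equation}\label{eq:wce}
\wce_t(\omega_N)^2=\sum_{\ell\ge1}\bigl(1+\ell(\ell+1)\bigr)^{-t}
\sum_{j=1}^{2\ell+1}\Bigl|\frac1N\sum_{i=1}^NY_{\ell j}(x_i)\Bigr|^2 .
\end{equation}
Every configuration satisfies $\wce_t\gtrsim N^{-t/2}$ \cite{HS}. Brauchart,
Saff, Sloan and Womersley \cite{BSSW} call a family a \emph{QMC design} for
$H^t$ if it attains this order. The supremum of such $t$ is its
\emph{strength}. Since $\wce_{3/2}\asymp D_2$, the next problem contains the
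previous one.

\begin{problem}\label{prob:strength}
For which $t$ are $s$-minimizers a QMC design for $H^t$?
\end{problem}

The computations in \cite{BSSW} suggest strength $3$ for $s=0$ and strength $2$
for $s=1$. The energy is a Sobolev norm of order $-(1-s/2)$, so its size
gives no direct access to these exponents.

\subsection{Nodal products}

The Shub--Smale condition numbers of the polynomial whose roots correspond to
$\omega_N$ are inversely proportional to the products
\[
P_i:=\prod_{j\ne i}|x_i-x_j|.
\]
The logarithmic energy determines only their geometric mean
$\overline P:=(P_1\cdots P_N)^{1/N}$. Etayo \cite{Etayo} studies how far
$P_i/\overline P$ can be from $1$ for elliptic Fekete configurations, and proves
$\max_iP_i/\min_iP_i\lesssim\sqrt N$.

\subsection{Scope and organization}

We answer Problem~\ref{prob:discrepancy} affirmatively for all $0\le s\le1$,
including the Thomson problem. For Problem~\ref{prob:strength} we reach the
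exponent $5/2-s$, endpoint included. This is $1/2$ below the values suggested in
\cite{BSSW}, which we do not prove. We also obtain local estimates for smooth
statistics and for the nodal products.

The equilibrium equations express the potential of a minimizer through a stress
tensor. We control this tensor with two competitors. The first replaces the
content of a cap by a copy of the content of another cap, and controls the trace.
The second slides the content of a cap along its boundary, and controls the
shear. Each costs a multiple of the length of the cut. A single cut can be used
for slips of all scales, and this gives a bound that is square-summable over
scales. The Thomson problem lies exactly at the endpoint that needs this
summability.

Several ingredients have antecedents. Cut-and-paste arguments with errors of
surface order are due, for long-range energies, to Alberti, Choksi and Otto
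\cite{ACO}; they were developed for Coulomb and Riesz systems under the name of
screening in \cite{RNS,PRN,AS}. For the planar logarithmic gas, Lebl\'e and
Serfaty \cite{LS} and Serfaty \cite{Serfaty} combine screening with transport to
control the anisotropic part of the first variation, and so the fluctuations of
smooth linear statistics. The case $s=0$ of Theorem~\ref{thm:local} is a
spherical counterpart of their results. Bounding the potential by moving a single
point, as in Lemma~\ref{lem:apriori}, is classical; see \cite{KM,Gotz}. To our
knowledge, the slip inequality of Proposition~\ref{prop:slip} is new.

Section~\ref{sec:main} contains the statements, Section~\ref{sec:setting} fixes
the microscopic setting, and Section~\ref{sec:proofs} contains the proofs.

\section{Main results}\label{sec:main}

\subsection{Cubature and discrepancy}

\begin{theorem}\label{thm:main}
Let $0\le s\le1$ and $1<t\le\frac52-s$. Every $s$-minimizer satisfies
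\[
\wce_t(\omega_N)\asymp N^{-t/2}.
\]
\end{theorem}
\seeproof{proof:main}

Thus elliptic Fekete configurations integrate functions in $H^{5/2}$ with error
$O(N^{-5/4})$. The exponent $t=3/2$ is admissible for every $s$ in the theorem.

\begin{corollary}\label{cor:discrepancy}
Let $0\le s\le1$. Every $s$-minimizer, and in particular every solution of the
Thomson problem, satisfies
\[
D_2(\omega_N)\asymp N^{-3/4},\qquad
\frac43N^2-\sum_{i,j}|x_i-x_j|\asymp\sqrt N .
\]
Moreover, for each radius $0<r<\pi$,
\begin{equation}\label{eq:variance}
\int_{\Sphere^2}\mathcal D(q,r)^2\dd\sigma(q)\lesssim\sqrt N\,\sin r .
\end{equation}
\end{corollary}
\seeproof{proof:discrepancy}

By \eqref{eq:variance}, the variance of the number of points in a cap is at most
a constant times its perimeter, measured in units of the spacing $N^{-1/2}$. This
is a sharp form of hyperuniformity in the sense of \cite{BGK}.

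\subsection{Local estimates and nodal products}

The next two results are uniform in the position of the cap.

\begin{theorem}\label{thm:local}
Let $0\le s\le1$, let $\omega_N$ be an $s$-minimizer, and let
$N^{-1/2}\le r\le\pi$. If $f$ is supported in a cap of radius $r$ and
$|\nabla^jf|\le r^{-j}$ for $0\le j\le4$, then
\[
\Bigl|\sum_{i=1}^Nf(x_i)-N\int f\dd\sigma\Bigr|\lesssim(r\sqrt N)^{s-1/2}.
\]
\end{theorem}
\seeproof{proof:local}

\begin{theorem}\label{thm:products}
Let $\omega_N$ be an elliptic Fekete configuration and let $N^{-1/2}\le r\le\pi$.
If $g$ is supported in a cap of radius $r$ and $|\nabla^jg|\le r^{-j}$ for
$0\le j\le2$, then
\[
\Bigl|\sum_{i=1}^Ng(x_i)\log\frac{P_i}{\overline P}\Bigr|\lesssim(r\sqrt N)^{3/2}.
\]
\end{theorem}
\seeproof{proof:products}

\begin{remark}
The cap contains about $n=r^2N$ nodes. Theorem~\ref{thm:products} says that the
smoothly weighted geometric mean of $P_i/\overline P$ over these nodes is
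$1+O(n^{-1/4})$. The log-balancedness problems of \cite{Etayo} ask for constant
bounds at individual nodes, and we do not address them here.
\end{remark}

\section{The rescaled sphere}\label{sec:setting}

Fix $0\le s\le1$ and an $s$-minimizer. We may assume that $N$ is large. Dilate
the configuration onto the sphere $S$ of area $N$, whose radius is
$L=\sqrt{N/4\pi}$. Let $m$ be the area measure on $S$, and put
\[
K(x,y):=k(|x-y|),\qquad \mu:=\sum_{i=1}^N\delta_{x_i},\qquad \nu:=\mu-m,\qquad
U:=K*\nu,
\]
where $G*\rho(x):=\int G(x,y)\dd\rho(y)$. We also write
\[
G[\rho,\rho']:=\iint_{x\ne y}G(x,y)\dd\rho(x)\dd\rho'(y),\qquad G[\rho]:=G[\rho,\rho].
\]
Since $K*m$ is constant, $K[\mu'-m]-K[\mu']$ has the same value for all measures
$\mu'$ of mass $N$. We use three known facts.
\begin{enumerate}
\item[(F1)] Distinct nodes are at distance at least $\delta$, where
$1\ge\delta\gtrsim1$; see \cite{Dragnev} for $s=0$ and \cite{DS} for $s>0$.
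\item[(F2)] If $s=0$, every point of $S$ is within a constant distance
$\varrho\ge1$ of a node \cite{LOC}; see also \cite[Theorem~2.2]{Etayo}.
\item[(F3)] If $s>0$, then $K[\nu]\ge-CN$ \cite{Wagner}.
\end{enumerate}

A function or vector field $f$ is a \emph{$j$-bump of scale $r$ at $p$} if it is
supported in $B(p,r)$ and $\|\nabla^if\|_{L^\infty}\le r^{-i}$ for $0\le i\le j$.
A \emph{field of scale $\lambda$ at $p$} is a tangent vector field $v$ such that
$v/\lambda$ is a $7$-bump of scale $\lambda$ at $p$. Sums over scales run over
powers of $2$. The main quantity to be estimated is
\[
W(p,\lambda):=\sup\Bigl\{\Bigl|\int U\Delta g\dd m\Bigr|:\
g\text{ is a $10$-bump of scale $\lambda$ at $p$}\Bigr\},\qquad1\le\lambda\le2L.
\]

\begin{definition}
A signed measure $\rho$ is \emph{regular} with exponent $\beta>0$ if it is the sum
of a bounded density and of unit atoms at mutual distances $\gtrsim1$, and if
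$|\int f\dd\rho|\lesssim r^\beta$ for every $2$-bump $f$ of scale $r\ge1$.
\end{definition}

We use the following exponents.
\[
\begin{array}{c|cccc}
 &s=0&0<s<1&s=1\text{ (critical case)}&s=1\\ \hline
\beta&1/4&s&1&3/4\\
s'&-1/8&s&1&1
\end{array}
\]
The case $s=1$ is treated twice: the argument with $\beta=1$ will show that $\nu$
is regular with $\beta=3/4$. Put $\kappa:=2\beta-s'$. Then $\beta-s'<1$ and
$0<\kappa\le1$, and $\kappa=1$ only in the critical case.

A \emph{kernel of scale $r$} is a function $G(x,y)$ that vanishes for $|x-y|>2r$
and has the following property. If $r=1$, then $|G|\lesssim|x-y|^{-1}$. If
$r\ge2$, then $G$ vanishes for $|x-y|<r/2$, and
$|\nabla_x^i\nabla_y^jG|\lesssim r^{-s'-i-j}$ for $i,j\le3$. A smooth dyadic
partition of unity in $|x-y|$ gives
\[
K=\sum_{1\le r\le4L}K_r,\qquad K_r(x,y)=k_r(|x-y|),
\]
where $K_r$ is a kernel of scale $r$. For $s=0$, the factor $r^{1/8}$ absorbs
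$\log r$.

For a vector field $v$, put $\Lie_v:=v(x)\cdot\nabla_x+v(y)\cdot\nabla_y$. If
$\Phi_t$ is the flow of $v$, the derivative of $G[(\Phi_t)_\#\rho]$ with respect to
$t$ is $(\Lie_vG)[(\Phi_t)_\#\rho]$. In particular,
\begin{equation}\label{eq:lie}
\Lie_vK_r=\frac{k_r'(|x-y|)}{|x-y|}\,(x-y)\cdot\bigl(v(x)-v(y)\bigr).
\end{equation}

\section{Proofs}\label{sec:proofs}

\subsection{Technical lemmas}

\begin{lemma}\label{lem:kernels}
Let $\rho,\rho'$ be regular, and suppose that any two distinct points carrying
atoms of $\rho$ or $\rho'$ are at distance $\gtrsim1$.
\begin{enumerate}
\item[(a)] If $H$ is supported in $B(p,r)\times B(p',r')$, with $r,r'\ge1$, and
$|\nabla_x^i\nabla_y^jH|\le r^{-i}r'^{-j}$ for $i,j\le2$, then
$|\iint H\dd\rho\dd\rho'|\lesssim(rr')^\beta$.
\item[(b)] If $G$ is a kernel of scale $r\ge2$, then
$|\nabla^j(G*\rho)|\lesssim r^{\beta-s'-j}$ for $j\le3$.
\item[(c)] Let $G$ be a kernel of scale $r$. If the first projection of
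$\supp G\cap(\supp\rho\times\supp\rho')$ is covered by $n$ caps of radius $r$, then
$|G[\rho,\rho']|\lesssim nr^\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (b), apply regularity to $\nabla_x^jG(x,\cdot)$. For (a), apply it first in $y$
and then in $x$. For $r\ge2$, (c) follows from (a) and a partition of unity in $x$.
For $r=1$, estimate the integral absolutely: $|x-y|^{-1}$ is locally integrable and
the atoms are separated.
\end{proof}

Fix a smooth $\varphi\ge0$ supported in $[1/2,2]$ with
$\sum_{\lambda\in2^{\mathbb Z}}\varphi(\lambda u)=1$ for $u>0$. Let $Q_\lambda$
multiply the spherical harmonics of degree $\ell$ by $\varphi(\ell\lambda/L)$. Then
$\nu=\sum_{\lambda<2L}Q_\lambda\nu$.

\begin{lemma}\label{lem:LP}
Let $j\in\{0,1,2\}$. For $\lambda\ge1$,
\begin{equation}\label{eq:LP}
|\Delta^{-j}Q_\lambda\nu(x)|\lesssim\lambda^{s-2+2j}
\int\frac{W(p,\lambda)}{(1+\dist(x,p)/\lambda)^3}\,\frac{\mathrm{d}m(p)}{\lambda^2}.
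\end{equation}
For $\lambda<1$, we have
$\int_{B(x,1)}|\Delta^{-j}Q_\lambda\nu|\dd m\lesssim\lambda^{2j}$ and
$\|Q_\lambda\nu\|_{L^2(m)}^2\lesssim N\lambda^{-2}$.

If $W(p,\lambda)\lesssim\lambda^\alpha$ for all $p,\lambda$, and $2-2j<s+\alpha<2$,
then $|\int f\dd\nu|\lesssim r^{s+\alpha}$ for every $2j$-bump $f$ of scale $r\ge1$.
\end{lemma}

\begin{proof}
We use the standard localization estimate \cite[Section~2.6]{DX}, \cite{NPW}. If
$b$ is smooth and supported in $[1/2,2]$, the kernel $Z$ of the multiplier
$b(\ell\lambda/L)$ satisfies
\[
|\nabla_y^iZ(x,y)|\le C\lambda^{-2-i}(1+\dist(x,y)/\lambda)^{-3},\qquad i\le10,
\]
where $C$ depends on finitely many derivatives of $b$. Together with (F1), this
gives the bounds for $\lambda<1$.

On harmonics of degree $\ell\ge1$, the eigenvalues of $-\Delta$ and of $K*$ are
\[
\frac{\ell(\ell+1)}{L^2}\qquad\text{and}\qquad
c_sL^{2-s}\frac{\Gamma(\ell+s/2)}{\Gamma(\ell+2-s/2)},\quad c_s>0.
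\]
The gamma quotient is comparable to $\ell^{s-2}$, and each derivative in $\ell$
gains a factor $\ell^{-1}$. Hence
$\Delta^{-j}Q_\lambda\nu(x)=\lambda^{s+2j}\int U\,\Delta Z(x,\cdot)\dd m$, with $Z$
as above and a uniform constant $C$. Decomposing $Z(x,\cdot)$ by a continuous
partition of unity of scale $\lambda$ gives \eqref{eq:LP}.

For the last assertion, write
\[
\int f\dd\nu=\sum_{\lambda\ge r}\int f\,Q_\lambda\nu\dd m
+\sum_{\lambda<r}\int\Delta^jf\;\Delta^{-j}Q_\lambda\nu\dd m.
\]
The terms are $O(r^2\lambda^{s+\alpha-2})$ for $\lambda\ge r$,
$O(r^{2-2j}\lambda^{s+\alpha-2+2j})$ for $1\le\lambda<r$, and
$O(r^{2-2j}\lambda^{2j})$ for $\lambda<1$. The three sums are $O(r^{s+\alpha})$.
\end{proof}

\begin{lemma}\label{lem:apriori}
We have $W(p,\lambda)\lesssim1$ if $s>0$, and $W(p,\lambda)\lesssim\log(2\lambda)$
if $s=0$. Consequently $\nu$ is regular, with $\beta=s$ if $s>0$ and with
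$\beta=1/4$ if $s=0$.
\end{lemma}

\begin{proof}
Put $U_i:=U-K(\cdot,x_i)$ and $u_i:=U_i(x_i)$, so that $\sum_iu_i=K[\nu]$. Moving
$x_i$ alone cannot lower the energy. Hence $U_i\ge u_i$ on $S$.

Let $s>0$. By (F3), $U\ge\max_iu_i\ge-C$. The mean of $U_i$ is negative, so
$u_i\le0$. The gradient of $U_i$ vanishes at $x_i$. By (F1), its Hessian on
$B(x_i,\delta/3)$ is bounded by $C\sum_{j\ne i}|x_i-x_j|^{-s-2}\lesssim1$. Thus
$U\le C+K(\cdot,x_i)$ on this cap. For $x\ne y$,
\[
\Delta_x|x-y|^{-s}=s^2|x-y|^{-s-2}+\frac{s(2-s)}{4L^2}|x-y|^{-s}>0.
\]
By the maximum principle, $U\le C$ outside the caps $B(x_i,\delta/3)$. Therefore
$\int_{B(p,\lambda)}|U|\dd m\lesssim\lambda^2$, and $W\lesssim1$.

Let $s=0$. Since $\Delta U_i\le2\pi$, the mean of $U$ on $B(x_i,\varrho)$ is at most
$u_i+C$. Also $U\ge u_i-\log|\cdot-x_i|$ everywhere. Fix a node
$x_j\in B(p,\varrho)$ and put $c:=u_j-\log(\lambda+3\varrho)$. Then $U\ge c$ on
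$B(p,\lambda+2\varrho)$. For a node $x_i\in B(p,\lambda+\varrho)$, the two bounds
for the mean of $U$ on $B(x_j,\varrho)$ give
$u_i\le u_j+\log(\lambda+3\varrho)+C$. Hence
\[
\int_{B(x_i,\varrho)}(U-c)\dd m\lesssim\log(2\lambda).
\]
There are $O(\lambda^2)$ such nodes by (F1), and their caps cover $B(p,\lambda)$ by
(F2). Thus $\int_{B(p,\lambda)}|U-c|\dd m\lesssim\lambda^2\log(2\lambda)$, which
gives the bound for $W$.

Regularity follows from Lemma~\ref{lem:LP} with $j=1$.
\end{proof}

\subsection{Cutting along a circle}\label{sec:cut}

In Sections~\ref{sec:cut}--\ref{sec:slip} we assume that $\nu$ is regular with the
exponent $\beta$ of one of the columns of the table. We consider a cap
\[
A=B(a,R),\qquad R_0\le R\le\pi L/2,\qquad\Gamma:=\partial A.
\]
Let $w:=C_0$, or $w:=C_0\log R$ in the critical case. Here $C_0$ is a large constant,
and $R_0$ is so large that $w\le R/8$.

\emph{In the critical case only, the implicit constants in these three subsections
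may contain a fixed power of $\log R$, or of $\log(2\lambda)$ in statements that
involve no cap.} With this convention, $w\lesssim1$ and
$\sum_{1\le r\le4R}r^{\kappa-1}\lesssim1$ in all cases.

\begin{lemma}\label{lem:droplet}
Let $\Omega$ be $A$ or its complement $A^c$. There is a regular measure
$\nu_\Omega$ of total mass zero, carried by $\Omega$, with the following properties.
It equals $\nu$ on $\Omega':=\{x\in\Omega:\dist(x,\Gamma)>w\}$. On the collar
$\Omega\setminus\Omega'$ it has a density of absolute value at most $1/2$.
\end{lemma}

\begin{proof}
Polar coordinates about $a$ give a Whitney partition
$\mathbf 1_{\Omega'}=\chi_*+\sum_Z\chi_Z$ of the following kind. Each $Z$ has a
dyadic size $h\in[1,R/8]$. The function $\chi_Z$ is supported in a set of diameter
$O(h)$ within distance $O(h)$ of $\partial\Omega'$, and the supports have bounded
overlap. It is bounded if $h=1$, and it is a bounded multiple of a $2$-bump of scale
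$O(h)$ if $h\ge2$. Finally, $\chi_*$ (if $\Omega=A$) or $1-\chi_*$ (if $\Omega=A^c$)
is a bounded multiple of a $2$-bump of scale $2R$.

Put $q_Z:=\int\chi_Z\dd\nu=O(h^\beta)$. Since $\nu(S)=0$, we also have
$q_*:=\int\chi_*\dd\nu=O(R^\beta)$. Let $\eta_Z$ be the uniform probability measure
on the part of the collar lying over an arc of $\Gamma$ of length $h$ next to
$\supp\chi_Z$. Let $\eta_*$ be the uniform probability measure on the whole collar.
Define
\[
\nu_\Omega:=(\chi_*\nu-q_*\eta_*)+\sum_Z(\chi_Z\nu-q_Z\eta_Z).
\]
The density on the collar is at most $Cw^{-1}\sum_{1\le h\le R}h^{\beta-1}$, where
$C$ contains no logarithm. This is at most $1/2$ if $C_0$ is large.

Let $f$ be a $2$-bump of scale $r$. A term of size $h\le r$ has mass zero, so we may
subtract from $f$ its value at a point of $\supp\chi_Z$. The term then contributes
$O(h^\beta\cdot h/r)$ to $\int f\dd\nu_\Omega$. Only $O(r/h)$ terms of this size meet
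$\supp f$. The sizes $h\le r$ therefore contribute
$O(\sum_{h\le r}h^\beta)=O(r^\beta)$.

The sum of the functions $\chi_Zf$ of sizes $h>r$ is a bounded multiple of a $2$-bump
of scale $r$, and contributes $O(r^\beta)$. The corresponding measures $q_Z\eta_Z$
contribute $O(r\sum_{r<h\le R}h^{\beta-1})=O(r^\beta)$. The term with $\chi_*$ is
estimated in the same way if $r\le R$. If $r>R$, it is $O(r^\beta+R^\beta)$, because
$\chi_*f$ or $(1-\chi_*)f$ is a bounded multiple of a $2$-bump of scale $2R$.
\end{proof}

A \emph{filling} of $A$ is a regular measure $\rho$ of total mass zero, carried by
$A$, such that $\rho+m|_A\ge0$ and the absolutely continuous part of $\rho+m|_A$ is
supported within distance $O(w)$ of $\Gamma$. The measure $\nu_A$ is a filling. The
next lemma is the only place where more than one point is moved by a finite amount.

\begin{lemma}\label{lem:comparison}
Every filling $\rho$ of $A$ satisfies $K[\rho]\ge K[\nu_A]-O(R)$.
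\end{lemma}

\begin{proof}
Let $\nu_0:=\nu-\nu_A-\nu_{A^c}$. It is regular, has mass zero, and is carried by the
two collars. We claim that
\begin{equation}\label{eq:cross}
|K[\rho_1,\rho_2]|\lesssim R
\end{equation}
if $\rho_1\in\{\nu_A,\rho\}$ and $\rho_2=\nu_{A^c}$, and also if $\rho_1=\nu_0$ and
$\rho_2\in\{\nu_0,\nu_A,\nu_{A^c}\}$.

For $r\le R$, only points within distance $O(r)$ of $\Gamma$ contribute to
$K_r[\rho_1,\rho_2]$. By Lemma~\ref{lem:kernels}(c), this term is
$O(Rr^{\kappa-1})$. For $r>R$, we use that $\rho_1$ has mass zero and is supported in
$B(a,2R)$. Subtracting from $K_r*\rho_2$ its value at $a$ and using
Lemma~\ref{lem:kernels}(b), we get
$|K_r[\rho_1,\rho_2]|\lesssim R^{1+\beta}r^{\beta-s'-1}$. These terms add up to
$O(R^\kappa)$. This proves \eqref{eq:cross}, and hence
\[
K[\nu]=K[\nu_A]+K[\nu_{A^c}]+O(R),\qquad
K[\rho+\nu_{A^c}]=K[\rho]+K[\nu_{A^c}]+O(R).
\]

It remains to show that $K[\nu]\le K[\rho+\nu_{A^c}]+O(R)$. The positive measure
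$\mu':=\rho+\nu_{A^c}+m$ has mass $N$. It consists of unit atoms and of a part $\xi$
with bounded density, supported within distance $O(w)$ of $\Gamma$. The mass $M$ of
$\xi$ is thus an integer, and $M\lesssim R$. The density of $\xi$ is at least $1/2$
on the outer collar. Hence meridians through $a$ divide $\xi$ into probability
measures $\xi_1,\dots,\xi_M$ whose supports have diameter $O(w)$.

Replace each $\xi_i$ by an independent random point with law $\xi_i$. The resulting
$N$-point configuration has expected energy
\[
K[\mu']-\sum_{i=1}^MK[\xi_i]\le K[\mu']+M\log(Cw).
\]
By minimality, this is at least $K[\mu]$.
\end{proof}

\subsection{The stress tensor}\label{sec:stress}

For each scale $r$, fix a smooth function $\phi_r(p,x)\ge0$ of $\dist(p,x)$,
supported in $\dist(p,x)\le r$, with $\int\phi_r(p,x)\dd m(p)=1$ and
$|\nabla^j\phi_r|\lesssim r^{-2-j}$. Let $\pi_p$ be the orthogonal projection onto
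$T_pS$. For regular $\rho$, define a function and a symmetric tensor field by
\begin{align*}
e_r^\rho(p)&:=\iint_{x\ne y}\phi_r(p,x)K_r(x,y)\dd\rho(x)\dd\rho(y),\\
\Sigma_r^\rho(p)&:=\iint_{x\ne y}\phi_r(p,x)\frac{k_r'(|x-y|)}{|x-y|}\,
\pi_p(x-y)\otimes\pi_p(x-y)\dd\rho(x)\dd\rho(y).
\end{align*}
By Lemma~\ref{lem:kernels}(c),
\begin{equation}\label{eq:density}
|e_r^\rho|+|\Sigma_r^\rho|\lesssim r^{\kappa-2}.
\end{equation}
Thus the \emph{energy density} $e:=\sum_re_r^\nu$ and the \emph{stress}
$\Sigma:=\sum_r\Sigma_r^\nu$ are bounded. The definitions are local, so
\begin{equation}\label{eq:locality}
e_r^{\nu_A}=\mathbf 1_Ae_r^\nu\quad\text{and}\quad
\Sigma_r^{\nu_A}=\mathbf 1_A\Sigma_r^\nu\quad
\text{at distance at least $C(r+w)$ from $\Gamma$}.
\end{equation}

\begin{lemma}\label{lem:stress}
Let $v$ be a field of scale $\lambda$, where $1\le\lambda\le\pi L/8$. Then
\begin{equation}\label{eq:balance}
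2\int U\dv v\dd m=\int\Sigma:\nabla v\dd m+O(\lambda).
\end{equation}
If $\lambda\le R/4$, then also
\begin{equation}\label{eq:traction}
(\Lie_vK)[\nu_A]=\int_A\Sigma:\nabla v\dd m+O(\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho$ be regular. For $r\le\lambda$, insert $1=\int\phi_r(p,x)\dd m(p)$ in
\eqref{eq:lie}. On the support of the integrand, Taylor's formula gives
\[
(x-y)\cdot(v(x)-v(y))=\nabla v(p):\pi_p(x-y)\otimes\pi_p(x-y)
+O\bigl(|x-y|^2r/\lambda\bigr).
\]
For $r\ge2$, each derivative of the remainder costs a factor $O(1/r)$. The remainder
vanishes unless $p$ lies in a cap of radius $O(\lambda)$. By
Lemma~\ref{lem:kernels}(c),
\[
(\Lie_vK_r)[\rho]=\int\Sigma_r^\rho:\nabla v\dd m
+O\Bigl(\lambda^2\cdot\frac r\lambda\cdot r^{\kappa-2}\Bigr).
\]
For $r>\lambda$, Lemma~\ref{lem:kernels}(b) gives
\[
(\Lie_vK_r)[\rho]=2\int v\cdot\nabla(K_r*\rho)\dd\rho
=O(\lambda^{1+\beta}r^{\beta-s'-1}).
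\]
Summing over $r$, we obtain
\[
(\Lie_vK)[\rho]=\sum_{r\le\lambda}\int\Sigma_r^\rho:\nabla v\dd m+O(\lambda).
\]
Moreover $\sum_{r>\lambda}\int|\Sigma_r^\nu||\nabla v|\dd m\lesssim\lambda^\kappa$.
Take $\rho=\nu_A$. The exceptional set in \eqref{eq:locality} meets $\supp v$ in a
set of area $O(\lambda r)$, so \eqref{eq:density} gives \eqref{eq:traction}.

For \eqref{eq:balance}, take $\rho=\nu$. It suffices to show that
$(\Lie_vK)[\nu]=2\int U\dv v\dd m$. If $\Phi_t$ is the flow of $v$, then
\[
(\Phi_t)_\#\nu=\bigl((\Phi_t)_\#\mu-m\bigr)+\bigl(t\dv v+O(t^2)\bigr)m.
\]
The energy of the first summand is minimal at $t=0$, and its potential tends to $U$
in $L^1$. Differentiating at $t=0$ gives the identity.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $F$ be $e$ or $\tr\Sigma$, and let $\overline F$ be its mean on $S$. For every
$2$-bump $g$ of scale $\lambda\in[1,\pi L]$,
\[
\int(F-\overline F)\,g\dd m=O(\lambda^{4/3}).
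\]
\end{lemma}

\begin{proof}
Only scales $r\le4R$ contribute to $K[\nu_A]=\sum_r\int e_r^{\nu_A}\dd m$. The
exceptional set in \eqref{eq:locality} has area $O(Rr)$. Hence \eqref{eq:density}
gives
\[
\int_Ae\dd m=K[\nu_A]+O(R).
\]
The same argument applies to $\tr\Sigma$. On the support of the integrand we have
$|\pi_p(x-y)|^2=|x-y|^2(1+O(r^2/L^2))$, which produces a further error
$\sum_{r\le4R}R^2r^\kappa/L^2\lesssim R$. Thus
\[
\int_A\tr\Sigma\dd m=V[\nu_A]+O(R),\qquad V(x,y):=|x-y|\,k'(|x-y|).
\]
If $s>0$, then $V=-sK$. If $s=0$, then $V=-1$. In that case, since $\nu_A$ has mass
zero, $V[\nu_A]$ is the number of its atoms, which is $m(A)+O(R)$.

Let $A'$ be another cap of radius $R$. A rotated copy of $\nu_{A'}$ is a filling of
$A$, and conversely. Lemma~\ref{lem:comparison} gives $K[\nu_A]=K[\nu_{A'}]+O(R)$. So
the means of $F$ on any two caps of radius $R$ differ by $O(1/R)$. Averaging over
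$A'$ shows that each of them is $\overline F+O(1/R)$.

Take $R=\lambda^{2/3}$; if this is less than $R_0$, the claim is trivial. Let $g_R(p)$
be the mean of $g$ on $B(p,R)$. By the symmetry of this averaging,
$\int(F-\overline F)g_R\dd m=O(\lambda^2/R)$. Also $\|g-g_R\|_{L^1}\lesssim R^2$, and
$F$ is bounded. Both errors are $O(\lambda^{4/3})$.
\end{proof}

A \emph{slip} of $A$ is a divergence-free field that is tangent to $\Gamma$. Its flow
preserves $m$ and $A$. For $\lambda\le R/4$ and $\dist(p,\Gamma)\le2\lambda$, define
\[
\tau_A(p,\lambda):=\max\Bigl\{\lambda^{-2}\Bigl|\int_A\Sigma:\nabla v\dd m\Bigr|:\
v\text{ is a slip of $A$ of scale $\lambda$ at $p$}\Bigr\}.
\]
Put $\tau_A(p,\lambda):=0$ if $\dist(p,\Gamma)>2\lambda$. By compactness of the class
of fields, the maximum is attained and is upper semicontinuous in $(a,p)$.

\begin{lemma}\label{lem:shear}
For $1\le\lambda\le R/4$ and $p\in S$,
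\[
W(p,\lambda)\lesssim\lambda^{-2/3}+\frac1{\lambda R}\int_S\tau_{B(a,R)}(p,\lambda)\dd m(a).
\]
The integrand is supported in a set of area $O(\lambda R)$.
\end{lemma}

\begin{proof}
Let $g$ be a $10$-bump of scale $\lambda$ at $p$, and write
$\nabla^2g=\frac12\Delta g\,\mathrm{Id}+T$, with $T$ symmetric and traceless. Apply
\eqref{eq:balance} to $\lambda^2\nabla g$ and Lemma~\ref{lem:trace} to
$\lambda^2\Delta g$. Since $\int\Delta g\dd m=0$, this gives
\begin{equation}\label{eq:onlyshear}
2\int U\Delta g\dd m=\int\Sigma:T\dd m+O(\lambda^{-2/3}).
\end{equation}

We represent $T$ as an average of slips. Let $\perp$ denote rotation by $\pi/2$, and
fix $\zeta\in C_c^\infty(-1,1)$ with $\zeta(0)=1$. For $a\in S$, put
\[
b_a:=\dist(a,\cdot)-R,\qquad\nn:=\nabla b_a,\qquad
\psi_a:=b_a\,\zeta(b_a/\lambda)\,T(\nn,\nn^\perp),\qquad v_a:=(\nabla\psi_a)^\perp.
\]
On $\partial B(a,R)$ we have $\psi_a=0$ and $v_a=T(\nn,\nn^\perp)\nn^\perp$. Thus
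$\lambda^3v_a$ is a bounded multiple of a slip of $B(a,R)$ of scale $\lambda$ at $p$.
It vanishes unless $|b_a(p)|\le2\lambda$.

Fix $x$, and let $a$ run over a circle centered at $x$. Then $\nn(x)$ is uniformly
distributed on the unit circle of $T_xS$, and $T(\nn,\nn^\perp)$ has mean zero. Hence
$\int\mathbf 1_{B(a,R)}\psi_a\dd m(a)=0$. The integrand is Lipschitz in $x$, so also
$\int\mathbf 1_{B(a,R)}v_a\dd m(a)=0$. We differentiate once more, in the sense of
distributions. The jump of $\mathbf 1_{B(a,R)}v_a$ across $\partial B(a,R)$ gives
\[
\int\mathbf 1_{B(a,R)}\nabla v_a\dd m(a)
=\frac{|\Gamma|}{2\pi}\int_{|\nn|=1}T(\nn,\nn^\perp)\,\nn\otimes\nn^\perp\dd\nn,
\]
where $|\Gamma|\asymp R$ is the length of a circle of radius $R$.

The symmetric part of the right-hand side is $|\Gamma|T/4$. To see this, take
$T=\operatorname{diag}(1,-1)$ and $\nn=(\cos\theta,\sin\theta)$. Then
$T(\nn,\nn^\perp)=-\sin2\theta$, and the symmetric part of $\nn\otimes\nn^\perp$ is
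$\frac12\bigl(\begin{smallmatrix}-\sin2\theta&\cos2\theta\\
\cos2\theta&\sin2\theta\end{smallmatrix}\bigr)$. Since $\Sigma$ is symmetric,
\[
\int\Sigma:T\dd m=\frac4{|\Gamma|}\int_S\Bigl(\int_{B(a,R)}\Sigma:\nabla v_a\dd m\Bigr)\dd m(a).
\]
The inner integral is $O(\lambda^{-1}\tau_{B(a,R)}(p,\lambda))$. Insert this in
\eqref{eq:onlyshear}.
\end{proof}

\subsection{The slip inequality}\label{sec:slip}

\begin{lemma}\label{lem:second}
Let $v$ and $v'$ be fields of dyadic scales $\lambda$ and $h$ at $p$ and $p'$, where
$1\le h\le\lambda\le\pi L/8$. Put $D:=\dist(p,p')$. For regular $\rho$,
\[
\bigl|(\Lie_{v'}\Lie_vK)[\rho]\bigr|\lesssim h^2(1+D/\lambda)^{-3/2}.
\]
\end{lemma}

\begin{proof}
Suppose that $D>4\lambda$. The supports of the fields are then at distance at least
$D/2$, so only mixed derivatives $\nabla_x\nabla_yK$ occur.
Lemma~\ref{lem:kernels}(a) gives the bound $(h\lambda)^{1+\beta}D^{-s-2}$. This is at
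most $h^2(\lambda/D)^{3/2}$, because $\beta\le1$.

Suppose that $D\le4\lambda$, and put $G_r:=\Lie_vK_r$. We distinguish three ranges.

If $r\le h$, apply $\Lie_{v'}$ to \eqref{eq:lie}. It turns $x-y$ into $v'(x)-v'(y)$.
It turns $v(x)-v(y)$ into $z(x)-z(y)$, where $z$ is the derivative of the
$\R^3$-valued function $v$ along $v'$. The $j$-th derivatives of $v$, $v'$ and $z$ are
$O(h^{1-j})$ for $1\le j\le4$. Hence $\Lie_{v'}G_r$ is a kernel of scale $r$. It
vanishes unless $x$ is within distance $O(h)$ of $p'$. By Lemma~\ref{lem:kernels}(c),
these scales contribute $O(\sum_{r\le h}(h/r)^2r^\kappa)=O(h^2)$.

For $r>h$ we use $(\Lie_{v'}G_r)[\rho]=2\int v'\cdot\nabla(G_r*\rho)\dd\rho$. If
$h<r\le\lambda$, then $G_r$ is a kernel of scale $r$ by \eqref{eq:lie}. By
Lemma~\ref{lem:kernels}(b), the term is $O(h^{1+\beta}r^{\beta-s'-1})$.

If $r>\lambda$, then
\[
G_r*\rho(x)=v(x)\cdot\nabla(K_r*\rho)(x)+\int v(y)\cdot\nabla_yK_r(x,y)\dd\rho(y).
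\]
For $1\le j\le3$, the $j$-th derivatives of the two summands are
$O(\lambda^{1-j}r^{\beta-s'-1})$ and $O(\lambda^{1+\beta}r^{-s'-1-j})$. Here we use
that $K_r$ satisfies the bounds of a kernel of scale $r$ for derivatives of every
fixed order. So the term is again $O(h^{1+\beta}r^{\beta-s'-1})$. The sum over all
$r>h$ is $O(h^\kappa)$.
\end{proof}

Define
\[
\Theta_A(p,\lambda):=\tau_A(p,\lambda)\min\{\tau_A(p,\lambda),\lambda^{-1/2}\}.
\]

\begin{proposition}\label{prop:slip}
Let $\{B(p_I,\lambda_I)\}_I$ be a finite family of caps with dyadic radii
$1\le\lambda_I\le R/4$. Assume that $\dist(p_I,\Gamma)\le2\lambda_I$ and that caps of
equal radius are disjoint. Then
\[
\sum_I\lambda_I^2\,\Theta_A(p_I,\lambda_I)\lesssim R.
\]
\end{proposition}

\begin{proof}
Number the caps so that their radii are nondecreasing. Put
$\tau_I:=\tau_A(p_I,\lambda_I)$. Choose slips $v_I$ of scale $\lambda_I$ at $p_I$ with
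$\int_A\Sigma:\nabla v_I\dd m=-\lambda_I^2\tau_I$. For a parameter $0<\varepsilon\le1$,
put
\[
t_I:=\varepsilon\min\{\tau_I,\lambda_I^{-1/2}\}.
\]
We transport $\nu_A$ by the flow of $v_1$ for time $t_1$, then by the flow of $v_2$ for
time $t_2$, and so on.

\emph{Every measure produced along the way is a filling, with uniform constants.}
At any stage, let $\Phi_\lambda$ be the composition of the flows of scale $\lambda$
applied so far, and put
$\Psi_\lambda:=\cdots\circ\Phi_{4\lambda}\circ\Phi_{2\lambda}\circ\Phi_\lambda$. The
current measure is $(\Psi_1)_\#\nu_A$. Flows of equal scale have disjoint supports, so
\[
|\nabla\Phi_\lambda^{\pm1}|\le1+C\lambda^{-1/2},\qquad
|\nabla^2\Phi_\lambda|\lesssim\lambda^{-3/2}.
\]
Hence the maps $\Psi_\lambda$ are uniformly bi-Lipschitz, and
$|\nabla^2\Psi_\lambda|\lesssim\lambda^{-1}$. They preserve $m$ and $A$. This gives all
the properties of a filling except the estimate for bumps.

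Let $f$ be a $2$-bump of scale $r$; we may assume that $r$ is dyadic. Write
\[
f\circ\Psi_1=f\circ\Psi_r+\sum_{1\le\lambda<r}(f_\lambda\circ\Phi_\lambda-f_\lambda),
\qquad f_\lambda:=f\circ\Psi_{2\lambda}.
\]
The first term is a bounded multiple of a $2$-bump of scale $O(r)$. The function
$f_\lambda$ has support of diameter $O(r)$, and it satisfies
$|\nabla f_\lambda|\lesssim r^{-1}$ and $|\nabla^2f_\lambda|\lesssim(r\lambda)^{-1}$.
Only $O(r/\lambda)$ caps of radius $\lambda$ in the family meet its support. On each of
them, $f_\lambda\circ\Phi_\lambda-f_\lambda$ is $O(\lambda/r)$ times a $2$-bump of scale
$\lambda$, and it vanishes elsewhere. Since $\nu_A$ is regular,
\[
\Bigl|\int f\circ\Psi_1\dd\nu_A\Bigr|\lesssim r^\beta+\sum_{1\le\lambda<r}\lambda^\beta
\lesssim r^\beta.
\]

\emph{The change of energy.} Let $\rho$ be the final measure. The difference
$K[\rho]-K[\nu_A]$ is the sum over $I$ of the time integral of $\Lie_{v_I}K$, evaluated
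on the current measure. We compare this integrand with $(\Lie_{v_I}K)[\nu_A]$ by
differentiating along the flows of the fields $v_J$ with $J\le I$. These have
$\lambda_J\le\lambda_I$, so Lemma~\ref{lem:second} gives
\[
K[\rho]-K[\nu_A]\le\sum_It_I(\Lie_{v_I}K)[\nu_A]
+C\sum_{J\le I}(t_I\lambda_I)(t_J\lambda_J)\,M_{IJ},
\]
where
\[
M_{IJ}:=\frac{\lambda_J}{\lambda_I}\Bigl(1+\frac{\dist(p_I,p_J)}{\lambda_I}\Bigr)^{-3/2}.
\]
Consider the block of $M$ with $\lambda_I=\lambda$ and $\lambda_J=h\le\lambda$. Caps of
equal radius are disjoint and lie along $\Gamma$. So the row sums of the block are
$O(1)$, and its column sums are $O(h/\lambda)$. By Schur's test, its norm is
$O((h/\lambda)^{1/2})$. Summing over the blocks shows that the double sum is
$O(\sum_It_I^2\lambda_I^2)$.

Put $X:=\sum_I\lambda_I^2\Theta_A(p_I,\lambda_I)$. Then
$\sum_It_I^2\lambda_I^2\le\varepsilon^2X$. There are $O(R/\lambda)$ caps of radius
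$\lambda$, so \eqref{eq:traction} gives
\[
\sum_It_I(\Lie_{v_I}K)[\nu_A]=-\varepsilon X+O\Bigl(\sum_I\lambda_I^{1/2}\Bigr)
=-\varepsilon X+O(R).
\]
Together with Lemma~\ref{lem:comparison}, this yields
$\varepsilon X\le C\varepsilon^2X+CR$, with $C\ge1$ independent of $\varepsilon$. Take
$\varepsilon=1/(2C)$.
\end{proof}

\subsection{Cubature and discrepancy}

\begin{proposition}\label{prop:W}
For every $0\le s\le1$,
\begin{gather}
W(p,\lambda)\lesssim\lambda^{-1/2}\qquad(p\in S,\ 1\le\lambda\le2L),\label{eq:Wsup}\\
\sum_{1\le\lambda\le2L}\lambda\int W(p,\lambda)^2\dd m(p)\lesssim N.\label{eq:Wsum}
\end{gather}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:apriori}, the results of Sections~\ref{sec:cut}--\ref{sec:slip}
apply; for $s=1$ we are at first in the critical case. Let $\lambda$ be dyadic with
$R_0\le\lambda\le\pi L/8$. Apply Proposition~\ref{prop:slip} with $R=4\lambda$ to a
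family consisting of one cap. It gives $\Theta_A(p,\lambda)\lesssim\lambda^{-1}$, and
hence $\tau_A(p,\lambda)\lesssim\lambda^{-1/2}$. Lemma~\ref{lem:shear} now gives
\eqref{eq:Wsup}. Smaller scales are covered by Lemma~\ref{lem:apriori}, and the
remaining scales by a partition of unity.

In the critical case we have only proved $W\lesssim\lambda^{-1/2}\log^C(2\lambda)$.
This implies $W\lesssim\lambda^{-1/4}$, so $\nu$ is regular with $\beta=3/4$ by
Lemma~\ref{lem:LP}. Repeating the argument with this exponent proves \eqref{eq:Wsup}
without logarithms. From now on we are not in the critical case.

For \eqref{eq:Wsum}, take $R=\pi L/2$ and write $A_a:=B(a,R)$. By \eqref{eq:Wsup}, the
boundedly many scales $\lambda>R/4$ contribute $O(N)$. For $\lambda\le R/4$, split the
integral in Lemma~\ref{lem:shear} according to whether
$\tau_{A_a}(p,\lambda)\le\lambda^{-1/2}$ or not. Denote the two normalized parts by
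$\tau'$ and $\tau''$. Then $W\lesssim\lambda^{-2/3}+\tau'+\tau''$. We multiply by $W$
and use \eqref{eq:Wsup} in the last term. Young's inequality and the Cauchy--Schwarz
inequality give
\begin{equation}\label{eq:Wsquare}
W(p,\lambda)^2\lesssim\lambda^{-4/3}+\tau'^2+\lambda^{-1/2}\tau''
\lesssim\lambda^{-4/3}+\frac1{\lambda L}\int\Theta_{A_a}(p,\lambda)\dd m(a).
\end{equation}

Fix $a$. For each $\lambda$, divide the band $\{\dist(p,\partial A_a)\le2\lambda\}$ into
cells that have bounded shape and diameter comparable to $\lambda$. In each cell choose
a point where $\Theta_{A_a}(\cdot,\lambda)$ is at least half of its supremum on the cell.
The caps of radius $\lambda$ about these points, for all $\lambda$ together, split into a
bounded number of families to which Proposition~\ref{prop:slip} applies. Therefore
\[
\sum_{1\le\lambda\le R/4}\int\Theta_{A_a}(p,\lambda)\dd m(p)\lesssim L.
\]
Multiply \eqref{eq:Wsquare} by $\lambda$, integrate in $p$, and sum over $\lambda$. The
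result is at most $CN\sum_\lambda\lambda^{-1/3}+CL^{-1}\cdot N\cdot L\lesssim N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]\phantomsection\label{proof:main}
The lower bound is in \cite{HS}. The functions $N^{-1/2}Y_{\ell j}(\cdot/L)$ are
orthonormal in $L^2(m)$, and $Q_\lambda$ involves degrees $\ell\asymp L/\lambda$. Hence
\eqref{eq:wce} gives
\[
\wce_t(\omega_N)^2\asymp\frac1N\sum_{\lambda<2L}\Bigl(\frac\lambda L\Bigr)^{2t}
\|Q_\lambda\nu\|_{L^2(m)}^2.
\]
By Lemma~\ref{lem:LP} and $t>1$,
\[
\sum_{\lambda<1}\lambda^{2t}\|Q_\lambda\nu\|_{L^2(m)}^2
\lesssim N\sum_{\lambda<1}\lambda^{2t-2}\lesssim N.
\]
For $\lambda\ge1$, \eqref{eq:LP} gives
$\|Q_\lambda\nu\|_{L^2(m)}^2\lesssim\lambda^{2s-4}\int W(p,\lambda)^2\dd m(p)$. Since
$2t+2s-4\le1$, \eqref{eq:Wsum} shows that these scales also contribute $O(N)$. Thus
$\wce_t(\omega_N)^2\lesssim L^{-2t}\asymp N^{-t}$.
\end{proof}

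\begin{proof}[Proof of Corollary~\ref{cor:discrepancy}]\phantomsection\label{proof:discrepancy}
We return to the unit sphere. By the Funk--Hecke formula,
\[
\int\mathcal D(q,r)^2\dd\sigma(q)=\sum_{\ell\ge1}b_\ell(r)^2
\sum_j\Bigl|\sum_iY_{\ell j}(x_i)\Bigr|^2,\qquad
b_\ell(r)=\frac{\sin^2r}{4\ell}P^{(1,1)}_{\ell-1}(\cos r),
\]
where $P^{(1,1)}_{\ell-1}$ is a Jacobi polynomial. The classical estimate
\cite[Theorem~7.32.2]{Szego} gives $b_\ell(r)^2\lesssim\ell^{-3}\sin r$. The left-hand
side is therefore $O(N^2\wce_{3/2}(\omega_N)^2\sin r)$, and Theorem~\ref{thm:main}
gives \eqref{eq:variance}. Integrating in $r$ yields $D_2\lesssim N^{-3/4}$. The
remaining assertions follow from Beck's lower bound and \eqref{eq:stolarsky}.
\end{proof}

\subsection{Local estimates and nodal products}

In both proofs below we pass to $S$ and put $\lambda:=rL$. If $\lambda<1$, then
$\lambda\asymp1$, and we may replace $\lambda$ by $1$.

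\begin{proof}[Proof of Theorem~\ref{thm:local}]\phantomsection\label{proof:local}
By \eqref{eq:Wsup}, the last assertion of Lemma~\ref{lem:LP} applies with
$\alpha=-1/2$ and $j=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]\phantomsection\label{proof:products}
Here $s=0$ and $g$ is a $2$-bump of scale $\lambda$. The mean of the numbers $u_i$ of
Lemma~\ref{lem:apriori} is $K[\nu]/N=\overline e$, which is bounded. Hence
$\log(P_i/\overline P)=\overline e-u_i$. Write $gK$ for the kernel $g(x)K(x,y)$. Then
\[
\sum_ig(x_i)(u_i-\overline e)
=\int gU\dd m+\Bigl((gK)[\nu]-\overline e\int g\dd m\Bigr)-\overline e\int g\dd\nu.
\]
The last term is $O(\lambda^{1/4})$ by regularity.

Since $U=-2\pi\Delta^{-1}\nu$, we can estimate the first term by Lemma~\ref{lem:LP} and
\eqref{eq:Wsup}. Use $j=1$ for scales $h\ge\lambda$, and $j=2$, after integration by
parts, for $h<\lambda$. This gives
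\[
\Bigl|\int gU\dd m\Bigr|\lesssim\sum_{h\ge\lambda}\lambda^2h^{-1/2}
+\sum_{1\le h<\lambda}h^{3/2}+1\lesssim\lambda^{3/2}.
\]

For the middle term, let first $h\le\lambda$. Insert $1=\int\phi_h(p,x)\dd m(p)$ and
replace $g(x)$ by $g(p)$, as in Lemma~\ref{lem:stress}. Only two derivatives are needed
in Lemma~\ref{lem:kernels}(c), and we obtain
\[
(gK_h)[\nu]=\int g\,e_h^\nu\dd m+O(\lambda h^{\kappa-1}).
\]
For $h>\lambda$, Theorem~\ref{thm:local} gives $|\nabla^j(K_h*\nu)|\lesssim h^{-3/8-j}$
for $j\le2$. Hence $(gK_h)[\nu]=O(\lambda^{1/4}h^{-3/8})$. Also
$\int|g\,e_h^\nu|\dd m\lesssim\lambda^2h^{\kappa-2}$ by \eqref{eq:density}. Summing over
$h$ yields $(gK)[\nu]=\int g\,e\dd m+O(\lambda)$. By Lemma~\ref{lem:trace}, the middle
term is $O(\lambda^{4/3})$.
\end{proof}

\end{document}
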